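\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ent}{\mathbf{H}}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Products of consecutive algebraic integers]{Perfect powers that are
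products of consecutive algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goldbach observed that a product of three consecutive positive integers is
not a square, and Erd\H{o}s and Selfridge showed that no product of two or
more is a perfect power. Rational solutions to the same equation have been
studied by Sander, Bennett and Siksek, Pratt, and Xu. We extend the
Erd\H{o}s--Selfridge theorem to every number field $K$: once $k$ exceeds an
effective bound depending only on $K$, the product $(x+1)\cdots(x+k)$ is
never a non-zero perfect power for $x$ an integer of $K$. The same holds for
$S$-integers, apart from explicit families of squares. The proof combines
descent, linear forms in logarithms, Runge's method, an entropy estimate and
the larger sieve.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Goldbach remarked in 1724 that the product of three consecutive positive
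integers cannot be a square (see \cite[Chapter XXIII]{Dickson}). This is
false for Gaussian integers, since
\[
(i-1)\cdot i\cdot(i+1)=(1-i)^2,
\]
and longer examples occur in other rings, for instance
\[
(\sqrt2-2)(\sqrt2-1)\sqrt2\,(\sqrt2+1)(\sqrt2+2)=(-\sqrt2)^3.
\]
Both are solutions to the equation
\begin{equation}\label{eqn:main}
(x+1)(x+2)\cdots(x+k)=y^\ell,\qquad y\ne0,\quad k\ge2,\quad \ell\ge2.
\end{equation}
For $x\in\Z$, Erd\H{o}s \cite{Erdos} proved that $k$ is bounded by an
absolute constant, and Erd\H{o}s and Selfridge \cite{ES} that there are no
solutions at all.

Rational values $x=n/d$ lead to products of terms in arithmetic
progression, and to conjectures of Erd\H{o}s and of Sander \cite{Sander}.
For positive terms, Marsza{\l}ek \cite{Marszalek} bounded $k$ in terms of
$d$, while Shorey and Tijdeman \cite{ShT} bounded it in terms of $\ell$ and
the number of prime factors of $d$. Bennett and Siksek \cite{BS1},
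\cite{BS2} used Frey--Hellegouarch curves to bound prime exponents $\ell$
in terms of $k$. Pratt \cite{Pratt1}, \cite{Pratt2} treated exponents
$\ell\le(\log\log k)^{1/5}$, and very recently Xu \cite{Xu} determined all
rational solutions to \eqref{eqn:main} with $k$ large.

Much less is known over a number field $K$. For \emph{fixed} $k$, the
integral solutions are effectively bounded, with obvious exceptions, by work
of Trelina, Brindza, and Shorey and Tijdeman (see \cite{BEG}). However, we
know of no field $K\ne\Q$ for which $k$ itself has been bounded, even when
$\ell=2$ and $x$ is an algebraic integer. In this paper we give such a bound
for every $K$. Let $S$ be a finite set of places of $K$ containing the
infinite places, and let $\OO_S$ be the ring of $S$-integers. Call a
solution to \eqref{eqn:main} \emph{exceptional} if
\[
\ell=2,\qquad x\in\tfrac12+\Z,\qquad \lvert 2x+k+1\rvert\le2.
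\]

\begin{thm}\label{thm:main}
There is an effectively computable constant $k_0=k_0(K,S)$ such that every
solution to \eqref{eqn:main} with $k\ge k_0$, $x\in\OO_S$ and $y\in K$ is
exceptional. In particular, if $k$ is large in terms of $K$ alone, then
\eqref{eqn:main} has no solutions in the ring of integers of $K$.
\end{thm}

Neither the dependence on $K$ nor the exceptions can be removed.
\begin{enumerate}
\item[(i)] Given $k$, $\ell$ and a non-zero $y\in\Z$, equation
\eqref{eqn:main} has an integral solution $x$ in a field of degree at most
$k$.
\item[(ii)] In an exceptional solution, all but at most two factors pair off
with their negatives. The value $2x+k+1=0$ gives a square in $\Q$ whenever
$4\mid k$, as noted in \cite{BS1}. The value $1$ gives a square in
$\Q(\sqrt2)$ whenever $k$ is an odd square (compare \cite{Pratt2}). The
value $2$ gives a square in $\Q(\sqrt3)$ whenever $k$ is even and
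$k^2-3m^2=1$ for some $m \in \Z$.
\item[(iii)] The substitution $x\mapsto-x-k-1$ multiplies the product by
$(-1)^k$. It accounts for the values $-1$ and $-2$.
\end{enumerate}

Theorems 2.1--2.3 of \cite{BEG} concern $f(x)=y^\ell$ with $x,y\in\OO_S$,
where $f\in\OO_S[X]$ is separable of degree at least $2$. They bound $\ell$
effectively unless $y$ is zero or a root of unity. For each $\ell$ they
bound the heights of $x$ and $y$ effectively unless $\deg f=\ell=2$.
Applying them for each $k<k_0$, we obtain the following.

\begin{cor}
Equation \eqref{eqn:main} has only finitely many non-exceptional solutions
$(x,y,k,\ell)$ with $x,y\in\OO_S$, $(k,\ell)\ne(2,2)$ and $y$ not a root of
unity. They can be determined effectively.
\end{cor}

We deduce Theorem~\ref{thm:main} from a stronger statement. Given $k$, call
$\alpha\in K^*$ an \emph{almost $\ell$-th power} if $\ell\mid\ord_\fp(\alpha)$
for every prime ideal $\fp$ which lies above a rational prime $p>k$ and has
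$\ord_\fp(\alpha)>0$. Such an ideal divides at most one of the $x+j$, so
every factor in a solution to \eqref{eqn:main} is an almost $\ell$-th power.
Call $x$ \emph{small} if $x=n/d$ with $n$ and $d\ge1$ coprime rational
integers and $\lvert n+jd\rvert<k^2$ for $1\le j\le k$.

\begin{thm}\label{thm:almost}
There is a constant $\delta>0$, depending only on $[K:\Q]$, with the
following property. Let $k$ exceed an effectively computable bound depending
on $K$ and $S$, let $\ell\ge2$ and let $x\in\OO_S$. If at least
$(1-\delta)k$ of the numbers $x+1,\dotsc,x+k$ are almost $\ell$-th powers,
then $x$ is small.
\end{thm}

For $x\in\Z$ and $\ell\ge3$, results of this shape go back to Shorey
\cite{Shorey}. Over $\Q$, Xu \cite[Theorem 1.2]{Xu} allows arbitrary
denominators but only $O(k/\log k)$ omitted terms. We are not able to treat
all $x\in K$. For a fixed exponent, however, the set $S$ may vary and grow
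with $k$.

\begin{thm}\label{thm:rational}
Let $\delta$ be as above, and let $k$ be sufficiently large in terms of $K$
and $\ell$. If $x,y\in K$ is a non-exceptional solution to \eqref{eqn:main},
then more than $k^\delta$ distinct prime ideals divide the denominator
of $x$.
\end{thm}

\bigskip

As in the work of Erd\H{o}s, we shall write the numerator of $x+j$ as
$\fa_j\fz_j^\ell$, where $\fa_j$ is supported above the primes $p\le k$.
After discarding a few indices,
\[
\prod\fa_j\quad\text{divides}\quad(k-1)!\,.
\]
Over $\Q$ this says that the $\fa_j$ have size at most about $k$ on average,
a fact on which the arguments of \cite{ES}, \cite{Pratt2} and \cite{Xu}
depend. In degree $g$ it only bounds their norms by $k^g$, and this loss
really occurs if $x$ is congruent to a rational integer modulo many prime
ideals of degree greater than one. Such ideals divide the discriminant of
$x$, so their number is controlled by the height of $x$. In the other
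direction, Runge's method \cite{Runge} bounds the height of $x$ by the
length of a multiplicative relation among the $\fa_j$. The main new step, in
Section~\ref{sec:height}, plays these two facts against each other.
Afterwards we follow Pratt \cite{Pratt2} and Xu \cite{Xu} in grouping the
indices into blocks with a large common divisor. No modularity is used.

\section{Descent}\label{sec:descent}

Let $g=[K:\Q]$ and put
\begin{equation}\label{eqn:constants}
M=g+10,\qquad \epsilon=\frac1{32M},\qquad \beta=\frac{\epsilon^2}{200g},
\qquad \eta=\frac{\beta^2}{8g},\qquad \delta=\frac{\beta\eta}{16}.
\end{equation}
We always suppose that $k$ is large. Unless we say otherwise, this lower
bound and all implied constants are effective and depend only on $K$.

We work in $F=\Q(x)$, which is one of the finitely many subfields of $K$.
For a place $v$ of $F$, let $\lvert\cdot\rvert_v$ extend the usual real or
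$p$-adic absolute value, and let $n_v=[F_v:\Q_v]/[F:\Q]$. The height of
$\alpha\in F$ is $h(\alpha)=\sum_vn_v\log\max(1,\lvert\alpha\rvert_v)$. The
rational prime below a prime ideal $\fp$ is denoted by $p$. We use freely
that a number field has $O(X)$ integral ideals of norm at most $X$, and that
its prime ideals of degree one satisfy Mertens' estimates \cite{Rosen}
\[
\sum_{\Norm\fp\le X}\frac{\log p}{p}=\log X+O(1),\qquad
\sum_{\Norm\fp\le X}\frac1p=\log\log X+c+o(1).
\]

In Sections~\ref{sec:descent}--\ref{sec:sieve} we assume that at least
$(1-\delta)k$ of the $x+j$ are almost $\ell$-th powers. Replacing $\ell$ by
a prime divisor, we take $\ell$ to be prime. If some $x+j$ vanishes then $x$
is small, so we exclude this case. Primes $p>k$ are unramified in $K$, and
so it makes no difference whether almost $\ell$-th powers are defined in $F$
or in $K$.

Let $\fd$ be the denominator ideal of $x$ in $F$, and let $\Sigma$ consist
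of the infinite places of $F$ and the prime divisors of $\fd$. The ideals
$\fn_j=(x+j)\fd$ are integral and coprime to $\fd$, and
$\gcd(\fn_i,\fn_j)$ divides $i-j$. The first lemma is the deletion argument
of Erd\H{o}s.

\begin{lem}\label{lem:descent}
There is a set $J\subseteq\{1,\dotsc,k\}$ with $\#J\ge(1-2\delta)k$ such
that
\[
\fn_j=\fa_j\fz_j^\ell\quad(j\in J),\qquad\quad
\prod_{j\in J}\fa_j\ \Big|\ (k-1)!\,.
\]
Here the $\fa_j$ and $\fz_j$ are integral ideals, and the $\fz_j$ are
pairwise coprime and supported above primes $p>k$.
\end{lem}
\begin{proof}
Start from the indices for which $x+j$ is an almost $\ell$-th power, and let
$\fa_j$ be the part of $\fn_j$ supported above the primes $p\le k$. For each
$\fp$ above such a prime, choose $j_\fp\in\{1,\dotsc,k\}$ maximizing
$\ord_\fp(\fn_j)$, and discard it. At most $g\pi(k)\le\delta k$ indices are
lost. Those that remain satisfy $\ord_\fp(\fa_j)\le\ord_\fp(j-j_\fp)$, and
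$(j_\fp-1)!\,(k-j_\fp)!$ divides $(k-1)!$.
\end{proof}

Only the conclusion of this lemma is used in
Sections~\ref{sec:linear}--\ref{sec:sieve}. If every $\fz_j$ is trivial,
that conclusion holds for any exponent, and we then \emph{replace $\ell$ by
$2$}. Otherwise some $\fz_j$ has norm greater than $k$. Since
$\log\Norm\fn_j\le g\,h(x+j)$, this gives
\begin{equation}\label{eqn:ellheight}
\ell\log k\le g\,\bigl(h(x)+\log 2k\bigr).
\end{equation}

Let $f\in\Z[X]$ be the primitive minimal polynomial of $x$, with leading
coefficient $a$, and put $\Delta=\lvert a\disc(f)\rvert$. The usual bound
for a discriminant in terms of the Mahler measure gives
\begin{equation}\label{eqn:Delta}
\log\Delta\ll h(x)+1.
\end{equation}

\begin{lem}\label{lem:regular}
Let $\fq$ be a divisor of $\fn_j$ that is coprime to $\Delta$. Then the
prime factors of $\fq$ are unramified, of degree one, and lie above distinct
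rational primes. Moreover $\fq\mid\fn_i$ if and only if
$i\equiv j\pmod{\Norm\fq}$. Every prime ideal of degree one that is coprime
to $\Delta$ divides $\fn_j$ for some $j\in\Z$.
\end{lem}
\begin{proof}
If $p\nmid\Delta$, then by Dedekind's theorem $p$ is unramified and the
primes above it correspond to the irreducible factors of $f$ modulo $p$. A
prime divides $\fn_j$ precisely when it corresponds to $X+j$. This proves
the first and last assertions. It follows that $\fq\cap\Z=(\Norm\fq)\Z$,
which gives the second.
\end{proof}

Finally, let $h_F$ be the class number of $F$ and put $L=h_F\,\ell^g$. The
group of classes in $F^*/F^{*\ell}$ whose valuations are all divisible by
$\ell$ is an extension of the $\ell$-torsion of the class group by the units
modulo $\ell$-th powers. It therefore has order at most $L$, and we have the
following.

\begin{lem}\label{lem:selmer}
Elements of $F^*$ whose ideals agree up to $\ell$-th powers of fractional
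ideals lie in at most $L$ classes of $F^*/F^{*\ell}$.
\end{lem}

\section{Linear forms in logarithms}\label{sec:linear}

Here $x\in\OO_S$, and constants may depend on $S$. We run the argument of
Schinzel and Tijdeman \cite{SchT}, keeping track of $k$. We need the
theorems of Matveev \cite{Matveev} and Yu \cite{Yu} in the following form
(see \cite[Proposition 3.10]{BEG}).

\begin{prop}\label{prop:Baker}
Let $v$ be a place of $F$, let $\alpha_1,\dotsc,\alpha_n\in F^*$, and let
$b_1,\dotsc,b_n$ be integers of absolute value at most $B$, where $B\ge3$.
If $\Lambda=\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1$ is non-zero, then
\[
\log\lvert\Lambda\rvert_v>-c\,\log B\prod_{i=1}^n\max\{1,h(\alpha_i)\},
\]
with $c$ effectively computable in terms of $n$, $F$ and $v$.
\end{prop}

\begin{lem}\label{lem:ell}
If $x\in\OO_S$, then $\ell\le(\log k)^2$.
\end{lem}
\begin{proof}
Suppose not. Then \eqref{eqn:ellheight} applies, so
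$h(x)\gg\ell\log k\ge(\log k)^3$. As
$\prod_J\Norm\fa_j\le k^{gk}$, there are distinct $i,j\in J$ for which
$\fa_i$ and $\fa_j$ have norm at most $k^{3g}$. Put $\rho=(x+i)/(x+j)$. Then
$h(\rho)=h(x)+O(\log k)$, and in particular $\rho$ is not a root of unity.

The ideal $(\fa_i/\fa_j)^{h_F}$ has a generator $\alpha$ with
$h(\alpha)\ll\log k$. Fix generators $\xi_0,\dotsc,\xi_r$ for the unit group
of $F$. Since $(\fz_i/\fz_j)^{h_F}$ is principal, we can write
\[
\rho^{h_F}=\alpha\,\xi_0^{b_0}\cdots\xi_r^{b_r}z^\ell,
\qquad 0\le b_0,\dotsc,b_r<\ell,\quad z\in F^*.
\]
Taking heights gives $\max\{1,h(z)\}\ll h(x)/\ell$. Now $\#\Sigma\le\#S$, so
some $v\in\Sigma$ has $\log\lvert x\rvert_v\ge h(x)/\#S$. At this place
$\lvert\rho^{h_F}-1\rvert_v\ll k/\lvert x\rvert_v$. By
Proposition~\ref{prop:Baker},
\[
h(x)\ll-\log\lvert\rho^{h_F}-1\rvert_v\ll
\log k\cdot\frac{h(x)}{\ell}\cdot\log\ell.
\]
Thus $\ell/\log\ell\ll\log k$, contradicting $\ell>(\log k)^2$.
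\end{proof}

\section{A criterion for small height}\label{sec:runge}

Runge's method cannot be applied directly, since $\Sigma$ may contain many
places and an $\ell$-th root may follow a different branch at each of them.
If there are enough multiplicative relations, we can choose one for which
all the branches agree. Write $\mathbf 1_A\in\Z^k$ for the characteristic
vector of $A\subseteq\{1,\dotsc,k\}$.

\begin{lem}\label{lem:runge}
Let $\cE\subset\Z^k$ have more than $\ell^{\#\Sigma}$ elements. Suppose that
\begin{enumerate}[(i)]
\item the numbers $\prod_j(x+j)^{e_j}$, for $e\in\cE$, all have the same
class in $F^*/F^{*\ell}$;
\item the difference of any two elements of $\cE$ is of the form
$\mathbf 1_A-\mathbf 1_B$, where $A$ and $B$ are disjoint and
$\#A=\#B\le s$.
\end{enumerate}
Then $h(x)\le4s\log(12k\ell^2)$.
\end{lem}
\begin{proof}
We may suppose $x\ne0$. Put $\lambda_v=4k$ for infinite $v$, and
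$\lambda_v=\lvert\ell\rvert_v^{-2}$ for finite $v$. Call $v$ \emph{large} if
$\lvert x\rvert_v>\lambda_v$. Large places belong to $\Sigma$. Recall that
$\ell^{2n}\binom{a/\ell}{n}\in\Z$ for all $a\in\Z$. Hence at a large place
the binomial series for $(1+j/x)^{1/\ell}$ converges to some
$r_{j,v}\in F_v$.

All $e\in\cE$ have the same coordinate sum, so
$\prod_j(1+j/x)^{e_j}=b\,w_e^\ell$ with $b,w_e\in F^*$ and $b$ independent
of $e$. For large $v$, the number $w_e^{-1}\prod_jr_{j,v}^{e_j}$ is one of
at most $\ell$ roots of $X^\ell-b$ in $F_v$. By the pigeonhole principle,
two distinct vectors $e$, $e'$ give the same root at every large place.
Write $e-e'=\mathbf 1_A-\mathbf 1_B$ as in (ii), with $t=\#A=\#B\ge1$, and
put
\[
\omega=\frac{w_e}{w_{e'}}\prod_{j\in B}(x+j),\qquad
\Phi(Z)=\prod_{j\in A}(1+jZ)^{1/\ell}\prod_{j\in B}(1+jZ)^{1-1/\ell}
=\sum_{n\ge0}c_nZ^n.
\]
Then $\omega\in F$ satisfies
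\begin{equation}\label{eqn:omega}
\omega^\ell=\prod_{j\in A}(x+j)\prod_{j\in B}(x+j)^{\ell-1},
\end{equation}
and $\omega=x^t\,\Phi(1/x)$ in $F_v$ for every large $v$. We have
$\ell^{2n}c_n\in\Z$. Also $\Phi$ is majorized by $(1-kZ)^{-t}$, so
$\lvert c_n\rvert\le2^t(2k)^n$. For $n\ge t$ let
\[
R_n=x^{n-t}\omega-\sum_{i=0}^nc_ix^{n-i}\in F.
\]

\medskip
\noindent\textbf{Claim:} $R_n\ne0$ for some $n$ with $t\le n\le3t$.

Otherwise the relation $R_n=xR_{n-1}-c_n$ gives $c_{t+1}=\cdots=c_{3t}=0$.
Now $P\Phi'=Q\Phi$, where $P=\prod_{j\in A\cup B}(1+jZ)$ has degree $2t$ and
$Q$ is a polynomial of smaller degree. Comparing coefficients of $Z^{n-1}$
expresses $nc_n$ as a linear combination of $c_{n-1},\dotsc,c_{n-2t}$. Thus
$c_n=0$ for all $n>t$, and $\Phi$ is a polynomial. This is impossible, as
$\Phi^\ell$ has a simple zero at $-1/j$ for $j\in A$.

\medskip
Fix $n$ as in the claim. We assert that
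\begin{equation}\label{eqn:local}
\lvert R_n\rvert_v\max(1,\lvert x\rvert_v)\le
\begin{cases}
\lambda_v^{n+1}&\text{if $v$ is finite},\\
(12k)^{n+1}&\text{if $v$ is infinite}.
\end{cases}
\end{equation}
If $v$ is large then $R_n=\sum_{i>n}c_ix^{n-i}$ in $F_v$. Thus
$\lvert xR_n\rvert_v$ is at most $\lambda_v^{n+1}$ in the finite case, and
at most $2^{t+1}(2k)^{n+1}\le(4k)^{n+1}$ in the infinite case. If $v$ is not
large then $\max(1,\lvert x\rvert_v)\le\lambda_v$. Using \eqref{eqn:omega},
we find $\lvert R_n\rvert_v\le\lambda_v^n$ in the finite case, and
\[
\lvert R_n\rvert_v\le(5k)^n+2^{t+1}(4k)^n\le3(8k)^n
\]
in the infinite case. This proves \eqref{eqn:local}. The product formula for
$R_n$ now gives $h(x)\le(n+1)\log(12k\ell^2)$, and $n+1\le4s$.
\end{proof}

\section{Bounding the height of $x$}\label{sec:height}

In this section and the next we assume that
\begin{equation}\label{eqn:assumption}
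\ell\le(\log k)^2\qquad\text{and}\qquad\#\Sigma\le g+k^\delta.
\end{equation}
No constant depends on $S$. For a random variable $Y$ with finitely many
values, $\Ent(Y)$ denotes its entropy, taken with natural logarithms. We use
three standard facts (see \cite{CT}). Entropy is subadditive. If $Y$ is
uniform and $Y'$ is a function of $Y$, then some value of $Y'$ has at least
$\exp(\Ent(Y)-\Ent(Y'))$ preimages. Lastly, a variable with non-negative
integer values and mean at most $\mu$ has entropy at most that of the
geometric distribution of mean $\mu$, namely
\[
\phi(\mu)=\log(1+\mu)+\mu\log(1+1/\mu).
\]

\begin{lem}\label{lem:height}
Under assumption \eqref{eqn:assumption}, we have $h(x)\le k^\beta$.
\end{lem}
\begin{proof}
Suppose not, and define $\theta\in(\beta,1]$ by $k^\theta=\min\{h(x),k\}$.
Put
\[
\sigma=\theta-\eta,\qquad s=\lceil k^\sigma\rceil,
\]
so that $\beta/2\le\sigma\le1-\eta$. Choose a subset $T\subseteq J$ of size
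$s$ uniformly at random, and let $\fa_T=\prod_{j\in T}\fa_j$. Then
\begin{equation}\label{eqn:entT}
\Ent(T)=\log\binom{\#J}{s}\ge(1-\sigma)s\log k-O(s).
\end{equation}
By Lemma~\ref{lem:descent}, the mean of $\ord_\fp(\fa_T)$ is at most
\[
\mu_\fp=\frac{\ord_\fp(p)\,s}{(1-2\delta)(p-1)}.
\]
Hence $\Ent(\fa_T)\le\sum\phi(\mu_\fp)$, summed over the $\fp$ that divide
some $\fa_j$. There are $O(s/\log s)$ of these with $p\le s$, and each
contributes $O(\log s)$. If $p>s$, then $\fp$ is unramified and
$1/\mu_\fp\le p/s$, so $\phi(\mu_\fp)\le\mu_\fp(\log(p/s)+2)$. Since
$\sum_{s<p\le k}1/p\ll1$, we obtain
\begin{equation}\label{eqn:entA}
\Ent(\fa_T)\le\frac{s}{1-2\delta}\,
\sideset{}{'}\sum_\fp\frac{\log(p/s)}{p}+O(s),
\end{equation}
where the sum is over those $\fp$ with $s<p\le k$ that divide some $\fa_j$.
By Lemma~\ref{lem:regular}, each of them has degree one or divides $\Delta$.
We split the sum into three parts.
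\begin{itemize}
\item For the primes of degree one we use $\log(p/s)\le(1-\sigma)\log p$,
which holds as $p\le k$. By Mertens' estimate they contribute at most
$(1-\sigma)^2\log k+O(1)$.
\item For the other primes with $p\le k^\theta$ we use
$\log(p/s)\le(\eta/\theta)\log p$. They contribute at most
$(g\eta^2/\beta)\log k+O(1)$.
\item The remaining primes divide $\Delta$ and have $k^\theta<p\le k$. If
there are any, then $\theta<1$ and $h(x)=k^\theta$. By \eqref{eqn:Delta}
they contribute at most $gk^{-\theta}\log\Delta\ll1$.
\end{itemize}
From \eqref{eqn:constants},
\[
(1-2\delta)(1-\sigma)-(1-\sigma)^2-\frac{g\eta^2}{\beta}
\ \ge\ \sigma(1-\sigma)-2\delta-\frac{g\eta^2}{\beta}
\ \ge\ \frac{\beta\eta}2-\frac{\beta\eta}8-\frac{\beta\eta}8=4\delta.
\]
Thus \eqref{eqn:entT} and \eqref{eqn:entA} give
$\Ent(T)-\Ent(\fa_T)\ge4\delta s\log k-O(s)\ge s$.

It follows that at least $\exp(s)$ sets $T$ have the same ideal $\fa_T$. For
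these sets, $\prod_{j\in T}(x+j)$ generates $\fa_T\fd^{-s}$ times the
$\ell$-th power of an ideal. By Lemma~\ref{lem:selmer}, at least $\exp(s)/L$
of these products have the same class in $F^*/F^{*\ell}$. As
$s\ge k^{\beta/2}$ and $\delta<\beta/2$, assumption \eqref{eqn:assumption}
shows that $\exp(s)/L>\ell^{\#\Sigma}$. We may therefore apply
Lemma~\ref{lem:runge} to the corresponding vectors $\mathbf 1_T$. We obtain
$h(x)\ll k^{\theta-\eta}\log k$, contradicting $h(x)\ge k^\theta$.
\end{proof}

\noindent\textbf{Remark.} The saving $\sigma(1-\sigma)$ has the same source
as that in Erd\H{o}s's multiplication table problem: the product $\fa_T$
forgets which factor supplied which prime. The primes of higher degree act
against this saving. Their cost is only of second order in $\eta$, because
the height of $x$ essentially confines them to $p\le k^{\sigma+\eta}$.

\section{A further descent}\label{sec:further}

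We continue to assume \eqref{eqn:assumption}. By Lemma~\ref{lem:height} and
\eqref{eqn:Delta} we have $\log\Delta\ll k^\beta$. This is enough to recover
the situation familiar over $\Q$. The device of removing one prime of
controlled size is taken from \cite[Lemma 2.2]{Xu}, and the blocks of
Lemma~\ref{lem:blocks} are modelled on those in \cite{Pratt2} and \cite{Xu}.

\begin{lem}\label{lem:factor}
For at least $\epsilon k/40$ indices $j\in J$ we can write
$\fa_j=\fq_j\fb_j$, where $\fq_j$ and $\fb_j$ are integral, $\fq_j$ is
coprime to $\Delta$, and
\[
\Norm\fq_j\le k^{1-\epsilon/40},\qquad\Norm\fb_j\le k^\epsilon.
\]
\end{lem}
\begin{proof}
Write $\fa_j=\fa_j'\fa_j''$, where $\fa_j'$ is coprime to $\Delta$ and
$\fa_j''$ is supported on the divisors of $\Delta$. Separating the primes at
$k^\beta$ shows that $\sum_{p\mid\Delta}\log p/(p-1)\le\beta\log k+O(1)$.
Hence, by Lemmas~\ref{lem:descent} and~\ref{lem:regular},
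\begin{equation}\label{eqn:mass}
\sum_{j\in J}\log\Norm\fa_j'\le k\log k+O(k),\qquad
\sum_{j\in J}\log\Norm\fa_j''\le g\beta k\log k+O(k).
\end{equation}

Let $\cP$ be the set of prime ideals of degree one, coprime to $\Delta$,
with $k^{\epsilon/4}<p\le k^{\epsilon/2}$. Only $O(k^\beta)$ primes divide
$\Delta$, so $\sum_\cP1/p=\log2+o(1)$. By Lemma~\ref{lem:regular} and
inclusion--exclusion, the number of $j\le k$ for which $\fn_j$ has a factor
in $\cP$ is at least
\[
\bigl(\log2-\tfrac12(\log2)^2-o(1)\bigr)k>0.45k.
\]
At least $0.4k$ of them lie in $J$. For these, let $\fq_j$ be $\fa_j'$
divided by one such factor. For the other $j\in J$, let $\fq_j=\fa_j'$. Then
\[
\sum_{j\in J}\log\Norm\fq_j\le(1-\epsilon/10)k\log k+O(k),
\]
so at most $(1-\epsilon/20)k$ indices have $\Norm\fq_j>k^{1-\epsilon/40}$.
By \eqref{eqn:mass}, at most $(\epsilon/100+o(1))k$ indices have
$\Norm\fa_j''>k^{\epsilon/2}$. As $2\delta\le\epsilon/100$, at least
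$\epsilon k/40$ indices of $J$ remain. For these we take
$\fb_j=\fa_j/\fq_j$.
\end{proof}

\begin{lem}\label{lem:blocks}
There are integers $0=u_0<u_1<\cdots<u_M\le k^\epsilon$, integral ideals
$\fc_0,\dotsc,\fc_M$ of norm at most $k^\epsilon$, and a set $\cB$ of at
least $k^{7/8}$ pairs of integers $(j,q)$ with $1\le q\le k$, such that
\begin{enumerate}[(i)]
\item the blocks $\{j+u_tq:0\le t\le M\}$, for $(j,q)\in\cB$, are pairwise
disjoint subsets of $J$;
\item for each $(j,q)\in\cB$ there is an ideal $\fq$ of norm $q$ with
$\fa_{j+u_tq}=\fq\fc_t$ for $0\le t\le M$;
\item writing $\tau=q/(x+j)$, for each $t$ the class of
\[
1+u_t\tau=\frac{x+j+u_tq}{x+j}
\]
in $F^*/F^{*\ell}$ is independent of $(j,q)\in\cB$.
\end{enumerate}
\end{lem}
\begin{proof}
Sort the indices of Lemma~\ref{lem:factor} according to the value $\fq$ of
$\fq_j$. Those with a given $\fq$ are congruent modulo $q=\Norm\fq$, by
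Lemma~\ref{lem:regular}. List them in increasing order and cut the list into
consecutive blocks of $M+1$ indices. At most $M$ indices are left over for
each $\fq$, and hence $O(k^{1-\epsilon/40})$ in all. For each $\fq$, at most
$k^{1-\epsilon}/q$ blocks have diameter exceeding $k^\epsilon q$. Summing
over $\fq$, there are $O(k^{1-\epsilon}\log k)$ such blocks, and we discard
them.

We are left with $\gg k$ disjoint blocks $\{j+u_tq\}$ with
$u_M\le k^\epsilon$. Put $\fc_t=\fb_{j+u_tq}$. There are
$O(k^{(2M+1)\epsilon})$ possibilities for the $u_t$ and the $\fc_t$. The
ideal generated by $1+u_t\tau$ is $\fc_t/\fc_0$ times an $\ell$-th power. So
once the $\fc_t$ are given, Lemma~\ref{lem:selmer} leaves at most
$L^M=(\log k)^{O(1)}$ possibilities for the classes in (iii). Since
$(2M+1)\epsilon<1/8$, at least $k^{7/8}$ blocks share all these data.
\end{proof}

Let $\Theta=\{q/(x+j):(j,q)\in\cB\}$.

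\begin{lem}\label{lem:small}
If $\#\Theta\le k^{1/8}$, then $x$ is small.
\end{lem}
\begin{proof}
At least $k^{3/4}$ pairs give the same element of $\Theta$. Any two of them
satisfy $q(x+j')=q'(x+j)$ with $j\ne j'$. Thus $q\ne q'$ and $x$ is
rational, say $x=n/d$ in lowest terms with $d\ge1$. A prime factor of
$\fz_j$ exceeds $k$, so it divides neither $q$ nor $n+j'd$. The relation
therefore forces $\fz_j$ to be trivial, and
\[
\lvert n+jd\rvert=q\Norm\fc_0\le k^{1+\epsilon}.
\]
This holds for two indices differing by at least $k^{3/4}-1$. Hence
$d\le3k^{1/4+\epsilon}$, and $\lvert n+id\rvert\le4k^{5/4+\epsilon}<k^2$ for
$1\le i\le k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:almost}}\label{sec:sieve}

Let $x\in\OO_S$, and allow the lower bound for $k$ to depend on $S$. By
Lemma~\ref{lem:ell} and the inequality $\#\Sigma\le\#S$, assumption
\eqref{eqn:assumption} holds. In view of Lemma~\ref{lem:small}, it is enough
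to show that $\#\Theta\le k^{1/8}$.

\subsection{Proof of Theorem~\ref{thm:almost}: sharper bounds for $x$ and
$\ell$}
Consider the vectors $\mathbf 1_{\{j+u_1q\}}-\mathbf 1_{\{j\}}$ for
$(j,q)\in\cB$. There are at least $k^{7/8}>\ell^{\#S}$ of them. By parts (i)
and (iii) of Lemma~\ref{lem:blocks}, they satisfy the hypotheses of
Lemma~\ref{lem:runge} with $s=2$. Thus
\[
h(x)\le8\log(12k\ell^2)\le9\log k.
\]
Either $\ell=2$ or \eqref{eqn:ellheight} applies. We conclude that
\begin{equation}\label{eqn:sharp}
\ell\le11g,\qquad h(\tau)\le12\log k\quad\text{for all }\tau\in\Theta.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:almost}: applying the larger sieve}
We now use the method of Gallagher \cite{Gallagher}. Write $R=\#\Theta$ and
suppose that $R>k^{1/8}$. Let $\cP$ be the set of prime ideals of $F$ of
degree one with $p\equiv1\pmod\ell$ and $k^{1/16}<p\le k^{1/8}$. Every prime
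of degree one of $F(\zeta_\ell)$ with norm in this range lies above a member
of $\cP$, and fewer than $\ell$ lie above any one member. By
\eqref{eqn:sharp} only finitely many fields $F(\zeta_\ell)$ occur, and
Mertens' estimate for them gives
\begin{equation}\label{eqn:weight}
\sum_{\fp\in\cP}\frac{\log p}{p}\ge\frac{\log k}{16\ell}-O(1).
\end{equation}

For $\fp\in\cP$, let $\nu_\fp$ be the size of the image of $\Theta$ in
$\mathbb P^1(\F_p)$, and let $\chi$ be a character of $\F_p^*$ of order
$\ell$. As $p>k^\epsilon$, the integers $u_1,\dotsc,u_M$ are distinct and
non-zero modulo $p$. Consider those $\tau\in\Theta$ whose reduction is
neither $\infty$ nor one of the $-1/u_t$. By Lemma~\ref{lem:blocks}(iii),
the $M$ values $\chi(1+u_t\tau)$ are the same for all of them. We detect
these values by orthogonality and apply Weil's bound
\cite[Theorem 5.41]{LN} to the sums
$\sum_{z\in\F_p}\chi(\prod_t(1+u_tz)^{a_t})$, where $0\le a_t<\ell$ and the
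$a_t$ are not all zero. This gives
\[
\nu_\fp\le p\,\ell^{-M}+O(\sqrt p)\le2p\,\ell^{-M}.
\]

By Cauchy's inequality, at least $R^2/\nu_\fp-R$ ordered pairs of distinct
elements of $\Theta$ have the same reduction at $\fp$. On the other hand,
let $\tau\ne\tau'$ belong to $\Theta$. The product formula for $\tau-\tau'$
shows that the sum of $\log p$ over the $\fp\in\cP$ at which they have the
same reduction is at most
\[
g\bigl(h(\tau)+h(\tau')+\log2\bigr)\le25g\log k.
\]
Summing over pairs and dividing by $R^2$, we obtain
\[
\frac{\ell^M}{2}\sum_{\fp\in\cP}\frac{\log p}{p}\ \le\
25g\log k+\frac1R\sum_{\fp\in\cP}\log p\ =\ 25g\log k+O(1).
\]
But $\ell^{M-1}\ge2^{g+9}\ge1024g$, so by \eqref{eqn:weight} the left-hand
side is at least $32g\log k-O(1)$. This contradiction proves
Theorem~\ref{thm:almost}.

\section{Completing the proof of Theorem~\ref{thm:main}}\label{sec:end}

By Theorem~\ref{thm:almost}, it remains to consider small $x$. The first
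lemma follows classical lines (compare \cite[Section 5]{Xu}).

\begin{lem}\label{lem:half}
Let $x,y\in K$ satisfy \eqref{eqn:main}, with $x$ small and $k$ large in
terms of $K$. Then $\ell=2$, $x\in\frac12+\Z$, and the numbers $x+j$ are not
all of the same sign.
\end{lem}
\begin{proof}
Write $x=n/d$ in lowest terms with $d\ge1$. If $p\nmid d$ is unramified in
$K$, then $\ell$ divides the exponent of $p$ in $\prod_j(n+jd)$. This is the
only property we use. It is preserved by $x\mapsto-x-k-1$, so we may suppose
that $N=\max_j\lvert n+jd\rvert$ equals $n+kd$. Note that $N\ge(k-1)d/2$.

A prime $p>k$ divides at most one term, and at most to the first power since
$N<k^2$. Hence it divides none. The proof of Lemma~\ref{lem:descent} now
provides $m\ge k-\pi(k)$ terms whose product divides $(k-1)!$. Arrange them
by increasing absolute value. The $i$-th has absolute value at least
$(i-1)N/(4k)$. Indeed, if $N\ge2kd$ then every term is at least $N/2$, and
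otherwise we use the lower bound $(i-1)d/2$. Thus
\[
\left(\frac{N}{4k}\right)^{m-1}\le\frac{(k-1)!}{(m-1)!}\le k^{\pi(k)},
\]
whence $N\ll k$ and $d\ll1$.

By the prime number theorem for arithmetic progressions, the interval
$(N-(k-1)d/4,N]$ contains a prime $p\equiv n\pmod d$. This prime is one of
the terms and exceeds $N/2$. It is therefore unramified in $K$ and coprime
to $d$, and the only other term it can divide is $-p$. So $\ell=2$ and $-p$
is a term. It follows that $d\mid2$. If $d=1$ then some term vanishes, so
$d=2$.
\end{proof}

\begin{lem}\label{lem:exceptional}
Under the hypotheses of Lemma~\ref{lem:half}, the solution is exceptional.
\end{lem}
\begin{proof}
Replace $K$ by $K'=K(\sqrt{-1})$. Using $x\mapsto-x-k-1$, we may then
suppose that $e=2x+k+1\ge0$. Put $x'=-x-1$, which is positive by
Lemma~\ref{lem:half}. Pairing each negative factor in \eqref{eqn:main} with
its opposite, we find that
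\begin{equation}\label{eqn:short}
(x'+1)(x'+2)\cdots(x'+e)
\end{equation}
is a non-zero square in $K'$. Here $x'$ is an $S'$-integer, where $S'$ is
the set of places of $K'$ above $2$ and $\infty$. All the factors in
\eqref{eqn:short} are positive. Hence Theorem~\ref{thm:almost} and
Lemma~\ref{lem:half}, applied to $K'$ and $S'$ with $e$ in place of $k$,
bound $e$ effectively in terms of $K$. If $e\ge3$, then
\cite[Theorem 2.2]{BEG} bounds $x'$ effectively in terms of $K$ and $e$.
This is impossible for large $k$, because $k=2x'+e+1$. Thus $e\le2$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:almost} and
Lemma~\ref{lem:exceptional}.

\section{Proof of Theorem~\ref{thm:rational}}\label{sec:rational}

We follow Pratt \cite{Pratt1}, \cite{Pratt2} in appealing to a quantitative
form of Faltings' theorem, which here takes the place of
Section~\ref{sec:sieve}. The version we use is due to Dimitrov, Gao and
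Habegger \cite[Theorem 1.1]{DGH}.

\begin{prop}\label{prop:DGH}
Let $C$ be a smooth projective curve of genus $\gamma\ge2$ over a number
field $F$, and let $r$ be the rank of $\Jac(C)(F)$. Then
$\#C(F)\le c^{1+r}$, where $c$ depends only on $\gamma$ and $[F:\Q]$.
\end{prop}

In this section constants depend on $K$ and $\ell$, and we do not claim that
they are effective. Suppose that $x,y\in K$ satisfy \eqref{eqn:main}, and
that at most $k^\delta$ prime ideals divide the denominator of $x$. By
Lemma~\ref{lem:exceptional}, it suffices to prove that $x$ is small. As in
Section~\ref{sec:descent}, we pass to a prime exponent $\ell$, which is now
bounded. Then \eqref{eqn:assumption} holds, and by Lemma~\ref{lem:small} we
need only show that $\#\Theta\le k^{1/8}$.

Fix $\tau_0\in\Theta$ and let $D=\prod_{t=1}^M(1+u_t\tau_0)$. By
Lemma~\ref{lem:blocks}(iii), every $\tau\in\Theta$ is the $X$-coordinate of
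an $F$-rational point on the curve
\[
C\;:\;DY^\ell=\prod_{t=1}^M(1+u_tX).
\]
Its genus is bounded, and is at least $2$ since $M\ge11$. Let $W$ be the set
of prime ideals dividing
\[
\ell\,\fc_0\cdots\fc_M\prod_{0\le t<t'\le M}(u_{t'}-u_t).
\]
This ideal has norm $k^{O(1)}$, so $\#W\ll\log k/\log\log k$. Outside $W$
the valuations of $D$ are divisible by $\ell$, and $C$ has good reduction.

We bound the rank by descent (see \cite{Schaefer}). Let $F'=F(\zeta_\ell)$,
let $A=\Jac(C)$, and let $\psi$ be the isogeny $1-\zeta_\ell$ of $A$. Its
kernel is an $\F_\ell$-vector space of dimension less than $M$. It is
generated by differences of ramification points of $X$, and so is pointwise
defined over $F'$. Hence $A(F')/\psi A(F')$ embeds into the group of
homomorphisms from the absolute Galois group of $F'$ to $\ker\psi$ that are
unramified at the finite places not above $W$. By Kummer theory this group
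has dimension $O(1+\#W)$. Since $\psi^{\ell-1}$ is $\ell$ times an
automorphism, the rank of $A(F)$ is also $O(1+\#W)$.
Proposition~\ref{prop:DGH} now gives
\[
\#\Theta\le\#C(F)\le\exp\bigl(O(\log k/\log\log k)\bigr)\le k^{1/8},
\]
and Theorem~\ref{thm:rational} is proved.

\end{document}
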